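\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,paralist,hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\calA}{\mathcal A}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}

\begin{document}

\title{The Poisson--Boltzmann Theory, the Dielectric Boundary Force, and the Onsager--Samaras Law from the Statistical Mechanics of Charged Hard Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The Poisson--Boltzmann (PB) theory of molecular solvation neglects the correlations between ions and their interaction with image charges. We determine the resulting error for a dilute gas of charged hard spheres with arbitrary valences, at any fixed temperature. We prove that the exact mean potential and ionic densities agree with those of the PB theory, with the image self-energy included, up to the order of the square root of the concentration, and we identify the next term. These estimates are uniform in the volume and hold for every dielectric geometry. We deduce that the solvation free energy of a charged solute is its PB free energy, plus the osmotic work, plus an explicit logarithmic surface term, up to a bounded remainder. This derives the known formula for the dielectric boundary force from the Gibbs measure of the ions. We also prove the Onsager--Samaras law of 1934 for the surface tension of an electrolyte, including its constant term, with the thermodynamic limit taken first. The proofs combine the particle insertion identity with the maximum principle. They use neither charge symmetry nor cluster expansions.
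\end{abstract}

\tableofcontents

\section{Introduction}
\label{s:intro}

In the Poisson--Boltzmann (PB) description of molecular solvation, a surface $\Gamma$ separates a solute region $\Omega_-$ from a solvent region $\Omega_+$. The dielectric coefficient $\ve_\Gamma$ equals $\ve_\pm$ in $\Omega_\pm$, and the solute carries charges $Q_i$ at points $x_i$. The ions in the solvent are replaced by smooth concentrations, so that the electrostatic potential $\psi_\Gamma$ solves
\begin{equation}
\label{PBE}
-\nabla\cdot\ve_\Gamma\nabla\psi+\chi_{\Omega_+}B'(\psi)=\sum_{i=1}^NQ_i\delta_{x_i},
\qquad B(s)=\sum_{j=1}^Mc_j^\infty\left(e^{-q_js}-1\right).
\end{equation}
Here $q_j$ and $c_j^\infty$ are the charge and bulk concentration of the $j$th species, and $k_{\rm B}T$ is the unit of energy. Li, Zhang, and Zhou \cite{LZZ}, extending \cite{LCZ}, showed that the first variation of the associated free energy $E[\Gamma]$ with respect to $\Gamma$ is
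\begin{equation}
\label{qGamma}
q_\Gamma=\frac12\Big(\frac1{\ve_-}-\frac1{\ve_+}\Big)|\ve_\Gamma\partial_n\psi_\Gamma|^2
+\frac{\ve_+-\ve_-}{2}|\nabla_\Gamma\psi_\Gamma|^2+B(\psi_\Gamma),
\end{equation}
where the normal $n$ points into $\Omega_+$. The dielectric boundary force $-q_\Gamma n$ is the electrostatic force that moves the interface in the variational implicit-solvent model \cite{DSM}.

Formula \eqref{qGamma} is exact within the PB theory. Whether it gives the force that discrete ions produce is a different question. The PB theory replaces the average of a Boltzmann factor by the Boltzmann factor of the average potential. The resulting fluctuation error has been discussed since the work of Kirkwood \cite{Kirkwood}, and a dielectric boundary is one place where it is known to matter. For an uncharged solute we have $\psi_\Gamma=0$ and $q_\Gamma=0$, yet salt raises the surface tension of water. Wagner \cite{Wagner} attributed this to the repulsion of ions by their images. Onsager and Samaras \cite{OS} then predicted, for a symmetric salt and $\ve_-\ll\ve_+$, the excess surface tension
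\begin{equation}
\label{OSclassic}
\gamma\approx\frac{\kappa_{\rm D}^2}{16\pi}\Big(\log\frac{2}{\kappa_{\rm D}\ell_{\rm B}}-2\gamma_{\rm E}+\frac32\Big).
\end{equation}
Here $1/\kappa_{\rm D}$ is the Debye length, $\ell_{\rm B}=q_j^2/(4\pi\ve_+)$ is the Bjerrum length, and $\gamma_{\rm E}$ is Euler's constant.

We derive both \eqref{qGamma} and \eqref{OSclassic} from the primitive model of an electrolyte. The ions are hard spheres of radius $a$ with charges $q_j$ and activities $z_j=c_j^\infty L^{-2}$, and they are distributed according to the grand-canonical Gibbs measure. The radius, the charges, and the temperature are fixed and arbitrary. The only large parameter is $L$, which is proportional to the Debye length. We prove three results.

First, let $\Psi$ be the exact mean potential and $\rho_j$ the exact density of the $j$th species. Let $\psi$ and $c_j$ be their PB counterparts, computed with the image self-energy of an ion in the Boltzmann factor. If $\psi$ is of order one in the region open to the ions, then
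\begin{equation}
\label{intro1}
\Psi=\psi+O(L^{-1})\qquad\mbox{and}\qquad\rho_j=c_j\left(1+O(L^{-1})\right)
\end{equation}
at every point. The constants depend neither on the volume nor on the shape of the dielectric boundary, which may be arbitrarily rough. If the bare self-energy is replaced by the screened one, the Boltzmann relation between $\rho_j$ and $\Psi$ holds with relative error $O(L^{-9/8})$; cf.\ Theorem~\ref{t:PB}.

Second, consider a solute $L\Omega_-$ with charges $LQ_i$. In this scaling the nonlinearity of \eqref{PBE} is of order one. We show that the exact solvation free energy is
\begin{equation}
\label{intro2}
L\Big(E[\Gamma]+|\Omega_-|\sum_{j=1}^Mc_j^\infty\Big)
+\frac{\ve_+-\ve_-}{\ve_++\ve_-}\,\frac{\log L}{16\pi\ve_+}\int_\Gamma B''(\psi_\Gamma)\,dS+O(1),
\end{equation}
uniformly in the size of the container; cf.\ Theorem~\ref{t:solv}. Hence the force on the boundary is, to leading order, the sum of the force given by \eqref{qGamma} and the osmotic pressure; cf.\ Corollary~\ref{c:force}.

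Third, we compute the surface tension at a planar wall up to an error $o(L^{-2})$, for all valences, ionic radii, and dielectric contrasts; cf.\ Theorem~\ref{t:OS}. The volume tends to infinity before the concentration tends to zero. In the case considered by Onsager and Samaras, the result reduces to \eqref{OSclassic}.

The main difficulty is to bound the fluctuation $\Phi$ of the potential uniformly in the volume. Since the Coulomb kernel is not square integrable at infinity, such a bound is false for independent ions, and it expresses screening. We obtain it from the insertion identity \cite{Widom,NZ}, which says that the conditional density of the $j$th species is proportional to $e^{-q_j\Phi}$. A positive fluctuation thus attracts negative charge. This turns the moments of $\Phi$ into subsolutions of elliptic equations with a nonnegative zeroth-order term, and we estimate them by the maximum principle; cf.\ Lemmas~\ref{l:exp} and \ref{l:small}.

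We now compare these results with earlier work. Lieb and Lebowitz \cite{LL} established the thermodynamic limit of the bulk free energy. Brydges and Federbush \cite{BF} and Imbrie \cite{Imbrie} proved Debye screening in a homogeneous medium by the sine-Gordon transformation and a cluster expansion. Federbush and Kennedy \cite{FK} extended that method to two oppositely charged species in a ball, where surface effects appear. The work closest to \eqref{intro1} is that of Kennedy \cite{Kennedy83,Kennedy84}. He derived the Debye--H\"uckel theory and the nonlinear PB equation for charge-symmetric systems in a homogeneous medium, using correlation inequalities that require the symmetry. For the one-component Coulomb gas, Armstrong and Serfaty \cite{AS} proved local laws, and Boursier and Lebl\'e \cite{BL} recently obtained Debye--H\"uckel asymptotics in two dimensions. Thoma \cite{Thoma} bounded the correlation functions of that gas by a maximum principle, an idea related to our Lemma~\ref{l:exp}. None of these works treats a dielectric boundary.

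The expressions that we obtain are anticipated in the physics literature. Boltzmann distributions with a screened self-energy were proposed in \cite{NO,Wang}. Formal derivations of \eqref{OSclassic}, and of its extensions to finite contrast and to an ion exclusion layer, can be found in \cite{Levin,DH,MAP}. To our knowledge, no proof of \eqref{OSclassic} has been given, even for the logarithmic term.

Some remarks on the scope of the results are in order. The solvent remains a dielectric continuum, and all ions have the same radius. We do not prove decay of correlations. Nor do we prove that the solvation free energy and the surface tension converge as the volume tends to infinity at fixed $L$; our expansions hold for all their limit points. Finally, the force is measured by the work done in a displacement that is negligible on the scale of the solute but large compared with $a\log L$.

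Section~\ref{s:model} describes the ionic system and states the comparison with the PB theory. Section~\ref{s:energy} states the results on the free energy, the force, and the surface tension. The fluctuation estimates and Theorem~\ref{t:PB} are proved in Section~\ref{s:lemmas}. The remaining theorems are proved in Sections~\ref{s:proofsolv} and \ref{s:proofOS}.

\section{The Ionic System and the Poisson--Boltzmann Approximation}
\label{s:model}

\subsection{Assumptions and Auxiliary Functions}

We work under the following assumptions.
\begin{compactenum}
\item[A1.] The numbers $a>0$, $\ve_\pm>0$, $q_j\ne0$, and $c_j^\infty>0$ $(1\le j\le M)$ are fixed, and $\sum_jq_jc_j^\infty=0$. The activities are $z_j=c_j^\infty L^{-2}$.
\item[A2.] A \emph{medium} consists of an open set $\Omega\subseteq\R^3$, a measurable function $\ve$ with values between $\ve_-$ and $\ve_+$, and a bounded function $\nu\ge0$ with bounded support. We set $\calA=-\nabla\cdot\ve\nabla+\nu$, with zero Dirichlet condition on $\partial\Omega$ and at infinity.
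\item[A3.] The \emph{weight} $\theta:\R^3\to[0,1]$ is a Borel function and $\Lambda=\{\theta>0\}$ is bounded. For each $y\in\Lambda$, we have $B(y,12a)\subset\Omega$, $\nu=0$ on $B(y,12a)$, and $\ve=\ve_+$ on $B(y,a)$. The \emph{external potential} $\phi$ is a bounded Borel function on $\Lambda$.
\end{compactenum}
In the physical situations $\Omega=\R^3$, $\nu=0$, and $\theta$ is the characteristic function of the set available to the ionic centers. The other cases are needed for interpolation. We write
\begin{equation}
\label{constants}
\begin{gathered}
q=\max_j|q_j|,\qquad\Pi=\sum_jc_j^\infty,\qquad\kappa^2=\frac1{\ve_+}\sum_jq_j^2c_j^\infty,\\
k=\frac{\ve_+-\ve_-}{\ve_++\ve_-},\qquad\alpha=\frac{k}{16\pi\ve_+}.
\end{gathered}
\end{equation}
The inverse Debye length is $\kappa_{\rm D}=\kappa/L$.

Let $H$ be the completion of $C_{\rm c}^\infty(\Omega)$ in the norm $\|\nabla u\|_{L^2}$. For a bounded function $m\ge0$, let $Y_m$ be the Green's function of $\calA+m$, and let $G=Y_0$. We use the same letters for the integral operators. By \cite{LSW} and the maximum principle,
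\begin{equation}
\label{green}
0\le Y_m(x,y)\le G(x,y)\le\frac{C}{|x-y|},\qquad\int Y_m(x,y)m(y)\,dy\le1,
\end{equation}
where $C$ depends only on $\ve_\pm$. If $\ve=\ve_+$ near $x$, we define the self-energy
\[
W[m](x)=\frac12\lim_{y\to x}\Big(Y_m(x,y)-\frac1{4\pi\ve_+|x-y|}\Big),\qquad W=W[0].
\]
Thus $W(x)$ is the image energy of a unit charge at $x$. At distance $d$ from a half-space of coefficient $\ve_-$, it equals $\alpha/d$. It is bounded on $\Lambda$ by a constant depending only on $a$ and $\ve_\pm$; cf.\ Lemma~\ref{l:green}.

\subsection{The Gibbs Measure}

A configuration $X$ consists of ions of species $j_1,\dots,j_n$ at points $y_1,\dots,y_n\in\Lambda$ whose mutual distances are at least $2a$. Its energy is
\[
U(X)=\sum_{i<l}q_{j_i}q_{j_l}G(y_i,y_l)+\sum_i\left[q_{j_i}^2W(y_i)+q_{j_i}\phi(y_i)\right].
\]
The partition function is
\begin{equation}
\label{Xi}
\Xi=\sum_{n\ge0}\frac1{n!}\sum_{j_1,\dots,j_n}\int e^{-U(X)}\prod_{i=1}^nz_{j_i}\theta(y_i)\,dy_i,
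\end{equation}
where the integrals are over non-overlapping configurations. The sum is finite, since $\Lambda$ is bounded. Dividing its terms by $\Xi$ defines the Gibbs measure, with expectation $\E$. We denote by $\rho_j$ the mean density of the centers of the $j$th species, and by
\[
\Psi=\phi+G\Big(\sum_jq_j\rho_j\Big)
\]
the mean potential.

\subsection{The Poisson--Boltzmann Approximation}

Given a bounded function $W_*$ on $\Lambda$, we define
\begin{equation}
\label{I}
I=\min_{u\in H}\Big\{\frac12\int\left(\ve|\nabla u|^2+\nu u^2\right)dx+\sum_j\int z_j\theta\,e^{-q_j^2W_*-q_j(\phi+u)}\,dx\Big\}.
\end{equation}
The functional is strictly convex and coercive, so it has a unique minimizer $u$. Since charges of both signs are present, the sum of the exponentials increases with $|u|$ when $|u|$ is large. Comparison with truncations of $u$ therefore gives
\begin{equation}
\label{ubound}
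|u|\le C\Big(1+\sup_\Lambda|\phi|+\sup_\Lambda|W_*|\Big).
\end{equation}
The function $\psi=\phi+u$ solves the PB equation
\begin{equation}
\label{PBgeneral}
\psi=\phi+G\Big(\sum_jq_jc_j\Big),\qquad c_j=z_j\theta\,e^{-q_j^2W_*-q_j\psi}.
\end{equation}
Note that $\Psi-\psi$ is defined on all of $\Omega$.

\begin{theorem}
\label{t:PB}
Let $K>0$. There exist $L_0$ and $C$, depending only on $K$ and the parameters in {\rm A1}, with the following property. Assume {\rm A1--A3}, $L\ge L_0$, and
\begin{equation}
\label{hyp}
|W-W_*|\le K/L\quad\mbox{and}\quad|\psi|\le K\qquad\mbox{on }\Lambda.
\end{equation}
\begin{compactenum}
\item[\rm(1)] We have $|\Psi-\psi|\le C/L$ in $\Omega$ and $|\rho_j-c_j|\le Cc_j/L$ on $\Lambda$.
\item[\rm(2)] With $m_0=\sum_jq_j^2c_j$, we have on $\Lambda$
\begin{equation}
\label{boltz}
\rho_j=z_j\theta\,e^{-q_j\Psi-q_j^2W[m_0]}\,(1+r_j),\qquad|r_j|\le CL^{-9/8}.
\end{equation}
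\end{compactenum}
\end{theorem}

One may always take $W_*=W$. By \eqref{ubound}, a bound on $\phi$ then suffices for \eqref{hyp}. Deep inside a homogeneous electrolyte, $W[m_0]$ approaches $-\kappa/(8\pi\ve_+L)$, and \eqref{boltz} becomes the Debye--H\"uckel limiting law. In particular, the rate for the densities in Part (1) cannot be improved.

\section{Solvation Free Energy, Boundary Force, and Surface Tension}
\label{s:energy}

In this section $\Omega=\R^3$ and $\nu=0$.

\subsection{Solvation Free Energy and the Dielectric Boundary Force}

Let $\Omega_-$ be a bounded open set, not necessarily connected, with a $C^3$ boundary $\Gamma$. Let $\Omega_+=\R^3\setminus\overline{\Omega_-}$, and fix charges $Q_i$ at distinct points $x_i\in\Omega_-$. Let $\phi_\Gamma$ be their potential in the medium $\ve_\Gamma$ without ions, and let $\phi_{\rm C}$ be their potential in the homogeneous medium $\ve_-$. Their reaction energy is $e_\Gamma=\frac12\sum_iQ_i(\phi_\Gamma-\phi_{\rm C})(x_i)$.

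Fix a ball $B_*=B(0,r_*)$ with $\overline{\Omega_-}\subset B(0,r_*/2)$. A \emph{container} is a Borel set $D\supseteq B_*$. The PB free energy is
\begin{equation}
\label{E}
E_D[\Gamma]=e_\Gamma-\min_{u\in H}\Big\{\int_{\R^3}\frac{\ve_\Gamma}2|\nabla u|^2dx+\int_{\Omega_+\cap D}B(\phi_\Gamma+u)\,dx\Big\},
\end{equation}
and the PB potential is $\psi_\Gamma=\phi_\Gamma+u$, with $u$ the minimizer. This is the free energy of \cite[Theorem 3.1]{LZZ}, with the grounded outer boundary placed at infinity.

For bounded $D$, let $\Xi_\Gamma$ be the partition function \eqref{Xi} with
\[
\ve(x)=\ve_\Gamma(x/L),\qquad\phi(x)=\phi_\Gamma(x/L),\qquad\theta=\chi_{\{x\in LD:\ {\rm dist}(x,L\Omega_-)\ge a\}}.
\]
Here $\phi$ is the potential of the charges $LQ_i$ at the points $Lx_i$, whose reaction energy is $Le_\Gamma$. Let $\Xi_\emptyset$ be the partition function without the solute, that is, with $\ve=\ve_+$, $\phi=0$, and $\theta=\chi_{LD}$. The exact solvation free energy is
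\[
F_{L,D}[\Gamma]=Le_\Gamma-\log\Xi_\Gamma+\log\Xi_\emptyset.
\]
For $D=\R^3$, we let $F_{L,D}[\Gamma]$ be any limit point of these numbers along bounded containers increasing to $\R^3$.

\begin{theorem}
\label{t:solv}
There exist $L_0$ and $C$ such that, for all $L\ge L_0$ and all bounded containers $D$, as well as for $D=\R^3$,
\[
\Big|F_{L,D}[\Gamma]-L\left(E_D[\Gamma]+\Pi|\Omega_-|\right)-\alpha\log L\int_\Gamma B''(\psi_\Gamma)\,dS\Big|\le C.
\]
The constants depend only on the parameters in {\rm A1}, on $r_*$, on the charges $Q_i$ and their distances to $\Gamma$, and on the $C^2$ character of $\Gamma$.
\end{theorem}

Following \cite{LZZ}, we vary $\Gamma$ by the flow $T_t$ of a smooth vector field $V$ supported in a small neighborhood of $\Gamma$, and we write $\Gamma_t=T_t(\Gamma)$.

\begin{corollary}
\label{c:force}
Fix $D$, bounded or equal to $\R^3$. If $t_L\to0$ and $L|t_L|/\log L\to\infty$, then
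\[
\lim_{L\to\infty}\frac{F_{L,D}[\Gamma_{t_L}]-F_{L,D}[\Gamma]}{L\,t_L}=\int_\Gamma(q_\Gamma+\Pi)\,V\cdot n\,dS,
\]
where $q_\Gamma$ is given by \eqref{qGamma}. In particular, if $\ve_+>\ve_-$, the limiting force $-(q_\Gamma+\Pi)n$ points into the solute.
\end{corollary}

\subsection{The Onsager--Samaras Law}

Let $Q_R=(0,R)^3$ and $\phi=0$. Denote by $\Xi_R^{\rm hom}$ the partition function with $\ve=\ve_+$ everywhere and $\theta=\chi_{Q_R}$. Denote by $\Xi_R$ the one with $\ve=\ve_+$ in $Q_R$, $\ve=\ve_-$ outside, and the ionic centers confined to the points of $Q_R$ at distance at least $a$ from $\partial Q_R$. The bulk pressure and the excess surface tension due to the ions are
\[
p(L)=\lim_{R\to\infty}\frac{\log\Xi_R^{\rm hom}}{R^3},\qquad\gamma_R(L)=\frac{p(L)R^3-\log\Xi_R}{6R^2}.
\]

\begin{theorem}
\label{t:OS}
The limit $p(L)$ exists for all large $L$, and
\[
\lim_{L\to\infty}\ \limsup_{R\to\infty}\ \left|L^2\gamma_R(L)-\sigma(L)\right|=0,
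\]
where
\begin{align}
\label{sigma}
\sigma(L)&=\frac{k\kappa^2}{16\pi}\Big(\log\frac L{\kappa a}-\gamma_{\rm E}+\frac12\Big)
+\frac{\kappa^2}{32\pi}\Big(2\log2-\frac{(1+k)^2}k\log(1+k)\Big)\nonumber\\
&\quad+\sum_{j=1}^Mc_j^\infty\Big[a+\int_a^\infty\Big(1-e^{-q_j^2\alpha/x}-\frac{q_j^2\alpha}x\Big)dx\Big].
\end{align}
For $k=0$, the quotient $k^{-1}\log(1+k)$ is understood to be $1$.
\end{theorem}

By Theorem~\ref{t:PB}, the bulk concentrations are $z_j(1+O(L^{-1}))$. They may therefore replace the activities in this expansion. To recover \eqref{OSclassic}, let all $|q_j|$ be equal and let $k\to1$, so that $q_j^2\alpha\to\ell_{\rm B}/4$. Then let $a\to0$, and use
\[
\int_a^\infty\Big(1-e^{-s/x}-\frac sx\Big)dx=s\Big(\log\frac as+1-\gamma_{\rm E}\Big)+o(1)\qquad(s>0).
\]
The quantity $L^{-2}\sigma(L)$ becomes exactly the right-hand side of \eqref{OSclassic}.

\section{Some Lemmas: Fluctuations of the Potential}
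\label{s:lemmas}

In this section, the constants $c,C>0$ and those implied by $O(\cdot)$ depend only on $K$ and the parameters in A1.

\subsection{Properties of Green's Functions}

\begin{lemma}
\label{l:green}
\begin{compactenum}
\item[\rm(1)] If $0\le m\le m_*$ for a constant $m_*$, then
\[
\int Y_m(x,y)m(y)|x-y|^{-1}dy\le C\sqrt{m_*}.
\]
\item[\rm(2)] Consider two media whose domains contain $B(x,r)$. Assume that on this ball they have $\nu=0$ and the same coefficient $\ve$, equal to $\ve_+$ near $x$. Then their self-energies satisfy
\[
\big|W[m](x)-\widetilde W[\tilde m](x)\big|\le\frac Cr+C\int_{B(x,r)}\frac{|m-\tilde m|(y)}{|x-y|^2}\,dy.
\]
In particular, $|W(x)|\le C/r$ if $\ve=\ve_+$ on the whole ball.
\item[\rm(3)] Let $\Omega=\R^3$ and $\nu=0$, and let the coefficients $\ve_0,\ve_1$ differ only on a set $S$. Let $G_0,G_1$ be their Green's functions. For bounded $f$ with bounded support,
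\[
\Big|\int f\,(G_1-G_0)f\,dx\Big|\le C\min_{i=0,1}\int_S|\nabla G_if|^2dx.
\]
\end{compactenum}
\end{lemma}

\begin{proof}
(1) By \eqref{green}, the integral over $B(x,r)$ is at most $Cm_*r$, and the rest is at most $1/r$. Take $r=m_*^{-1/2}$.

(2) The difference between $Y_m(x,\cdot)$ and the Dirichlet Green's function of $\calA+m$ in $B(x,r)$ solves the homogeneous equation in this ball. By \eqref{green} and the maximum principle, it lies between $0$ and $C/r$. The same holds in the second medium. The two Green's functions of the ball are compared by the resolvent identity and \eqref{green}.

(3) Let $u_i=G_if$. The integral on the left equals $\int(\ve_0-\ve_1)\nabla u_0\cdot\nabla u_1$. Testing the two equations with $u_1-u_0$ gives $\|\nabla(u_1-u_0)\|_{L^2}\le C\|\nabla u_i\|_{L^2(S)}$ for $i=0,1$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

We use Onsager's device of smearing the charges \cite{Onsager39}. There is an absolute constant $C_0$ with the following property: if $u$ is harmonic in $B(y,a)$ and $|x-y|\le b\le a/2$, then $|u(x)-u(y)|$ is at most $C_0b/a$ times the average of $|u|$ over $B(y,a)$. We fix $\lambda$ and $b\in(0,a/2]$ so that
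\begin{equation}
\label{lambda}
\lambda=12q,\qquad C_0\lambda b/a\le\min_j|q_j|.
\end{equation}
For $y\in\Lambda$, let $s_y$ be the uniform probability density on $B(y,b)$, and let $g(\cdot,y)=Gs_y$. By the mean-value property and \eqref{green},
\begin{equation}
\label{g}
g(x,y)=G(x,y)\quad\mbox{if }|x-y|>b,\qquad0\le g(x,y)\le\frac C{b+|x-y|}.
\end{equation}
Consequently, for bounded $f$ vanishing outside $\Lambda$,
\begin{equation}
\label{gG}
\Big|\int g(x,y)f(y)\,dy-Gf(x)\Big|\le C\sup|f|.
\end{equation}
The regular part of $G$ is harmonic in each variable on $B(y,a)$. Hence $\frac12\int s_yGs_y=W(y)+w_b$, where the constant $w_b$ is the same for all media. When $\phi=0$, it follows that
\begin{equation}
\label{Usmeared}
U(X)=\frac12\int f\,Gf\,dx-w_b\sum_iq_{j_i}^2,\qquad f=\sum_iq_{j_i}s_{y_i}.
\end{equation}

\subsection{The Insertion Identity}

For the rest of this section we assume \eqref{hyp} and take $L$ large. Thus $cL^{-2}\theta\le c_j\le CL^{-2}\theta$. We define the fluctuations of the charge and of the potential by
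\[
\varrho=\sum_iq_{j_i}s_{y_i}-\int\sum_jq_jc_j(y)\,s_y\,dy,\qquad\Phi=G\varrho.
\]
The hard cores imply $|\varrho|\le C$. The function $\Phi\in H$ is continuous in $\Omega$. It is bounded uniformly in $X$, although this bound depends on $\Lambda$.

Call $y\in\Lambda$ \emph{vacant} if no ionic center lies in $B(y,2a)$, and let $v(y)$ be the indicator of this event. Let $X^{j,y}$ be $X$ with an ion of species $j$ added at $y$. This addition changes $\Phi$ by $q_jg(\cdot,y)$. Singling out one particle in \eqref{Xi} gives the insertion identity \cite{Widom,NZ}
\begin{equation}
\label{insert}
\E\sum_iF(j_i,y_i,X)=\sum_j\int\E\left[\pi_j(y)F(j,y,X^{j,y})\right]dy
\end{equation}
for bounded $F$, where $\pi_j(y)=z_j\theta(y)v(y)e^{U(X)-U(X^{j,y})}$. In particular, $\rho_j=\E\pi_j$. By \eqref{PBgeneral}, \eqref{g}, and \eqref{gG},
\begin{equation}
\label{pi}
\pi_j=c_j\tau_j\,v\,e^{-q_j\Phi},\qquad\tau_j=e^{-q_j^2(W-W_*)+O(L^{-2})}=1+O(L^{-1}),
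\end{equation}
and $\tau_j$ does not depend on $X$.

\subsection{Exponential Moments}

The insertion identity gives no restoring effect at points that are not vacant. At such points we use the field of the nearby ion instead, through Part (2) of the next lemma.

\begin{lemma}
\label{l:local}
Let $y\in\Lambda$, and let $\bar\Phi(y)$ be the average of $|\Phi|$ over $B(y,a)$. The following hold for every configuration.
\begin{compactenum}
\item[\rm(1)] We have $e^{\lambda\Phi(y)}\le C\int s_ye^{\lambda\Phi}dx$. If $q_j>0$ and $x\in B(y,b)$, then
\[
\lambda\Phi(x)-q_j\Phi(y)\le\lambda\bar\Phi(y)+C.
\]
\item[\rm(2)] If $y$ is not vacant, then $e^{\lambda\Phi(y)}\le C\int_{B(y,3a)}|\nabla\Phi|^2e^{\lambda\Phi}dx$.
\end{compactenum}
\end{lemma}

\begin{proof}
(1) In $B(y,a)$ we have $|\Delta\Phi|\le C$, so $\Phi$ differs from a harmonic function by at most $C$. Jensen's inequality gives the first claim. We also get $|\Phi(y)|\le\bar\Phi(y)+C$ and, by \eqref{lambda}, $\lambda|\Phi(x)-\Phi(y)|\le q_j\bar\Phi(y)+C$. The second claim follows on writing its left-hand side as $\lambda(\Phi(x)-\Phi(y))+(\lambda-q_j)\Phi(y)$.

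(2) Let $|y_i-y|<2a$, $B'=B(y,3a)$, and $u=e^{\lambda\Phi/2}$. On $B(y_i,b)\subset B'$, the function
\[
-\ve_+\Delta\Phi=\frac{q_{j_i}}{|B(0,b)|}+O(L^{-2})
\]
has a fixed sign and absolute value at least $c$. We test it with $\zeta u^2$, where $\zeta\ge0$ is a cutoff function supported in $B(y_i,b)$ and equal to $1$ on $B(y_i,b/2)$. This gives
\[
\int_{B(y_i,b/2)}u^2\le C\int_{B'}\left(u|\nabla u|+|\nabla u|^2\right).
\]
By Poincar\'e's inequality, $\int_{B'}u^2\le C\int_{B(y_i,b/2)}u^2+C\int_{B'}|\nabla u|^2$. Young's inequality now yields $\int_{B'}u^2\le C\int_{B'}|\nabla u|^2$. We conclude by Part (1).
\end{proof}

\begin{lemma}
\label{l:exp}
We have $\calM:=\sup_{x\in\Omega}\E e^{\lambda|\Phi(x)|}\le C$.
\end{lemma}

\begin{proof}
We know that $\calM<\infty$. Let $A\ge1$ be a constant to be chosen, and assume $AL^{-2}\le1$. Below, $c$ and $C$ do not depend on $A$. Fix $x_0\in\Omega$, and set $m=AL^{-2}\theta$ and $w=Y_m(x_0,\cdot)$. Since $e^t-1\le te^t$, the chain rule gives, in the weak sense,
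\[
(\calA+m)(e^{\lambda\Phi}-1)\le\left(\lambda\varrho+m-\lambda^2\ve|\nabla\Phi|^2\right)e^{\lambda\Phi}.
\]
We truncate the gradient term, apply the comparison principle, and remove the truncation by monotone convergence. For every configuration, we obtain
\begin{equation}
\label{path}
e^{\lambda\Phi(x_0)}-1+\lambda^2\int w\,\ve|\nabla\Phi|^2e^{\lambda\Phi}dx\le\int w\,(\lambda\varrho+m)e^{\lambda\Phi}dx.
\end{equation}
By \eqref{insert}, the expectation of the right-hand side is $\int_\Lambda(P_1+P_2+P_3+P_4)\,dy$, where
\begin{align*}
P_1(y)&=\lambda\sum_{q_j>0}q_j\int s_yw\,\E\big[\pi_j(y)e^{\lambda\Phi+\lambda q_jg(\cdot,y)}\big]dx
-\lambda\sum_jq_jc_j(y)\int s_yw\,\E e^{\lambda\Phi}dx,\\
P_2(y)&=\lambda\sum_{q_j<0}q_j\int s_yw\,\E\big[\pi_j(y)e^{\lambda\Phi+\lambda q_jg(\cdot,y)}\big]dx\le0,\\
P_3(y)&=w(y)m(y)\,\E\big[v(y)e^{\lambda\Phi(y)}\big],\\
P_4(y)&=w(y)m(y)\,\E\big[(1-v(y))e^{\lambda\Phi(y)}\big].
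\end{align*}
Jensen's inequality gives $\E e^{\lambda\bar\Phi(y)}\le\calM$. Thus, by \eqref{g}, \eqref{pi}, and Lemma~\ref{l:local}(1),
\[
P_1(y)\le CL^{-2}\theta(y)\calM\int s_yw\,dx.
\]
Since $w\le C/|x_0-\cdot|$, the points $y\in B(x_0,13a)$ contribute at most $CAL^{-2}\calM$ in total.

For any other $y\in\Lambda$, the function $w$ is a nonnegative solution of $(\calA+m)w=0$ in $B(y,12a)$. By Harnack's inequality \cite[Theorem 8.20]{GT}, it is comparable to $w(y)$ on $B(y,3a)$. We estimate the contribution of these points in three parts.

First, $P_1\le CA^{-1}\calM\,wm$. By \eqref{green}, its integral is at most $C\calM/A$.

Second, choose $j$ with $q_j<0$. By \eqref{pi} and Lemma~\ref{l:local}(1),
\[
P_2+P_3\le wL^{-2}\theta\;\E\left[v\left(Ae^{\lambda\Phi}-c\,e^{(\lambda+|q_j|)\Phi}\right)\right]\le C_A\,wm,
\]
because the expression in parentheses is bounded above as a function of $\Phi$. The integral is at most $C_A$.

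Third, Lemma~\ref{l:local}(2) and Fubini's theorem bound the integral of $P_4$ by
\[
CAL^{-2}\,\E\int w|\nabla\Phi|^2e^{\lambda\Phi}dx.
\]
If $AL^{-2}$ is small, this is absorbed by the left-hand side of \eqref{path}.

The same argument applies after the signs of all charges and potentials are reversed. Taking the supremum over $x_0$, we get
\[
\calM\le C\left(A^{-1}+AL^{-2}\right)\calM+C_A.
\]
It remains to choose first $A$ and then $L$ large.
\end{proof}

\subsection{Small Fluctuations and Proof of Theorem~\ref{t:PB}}

\begin{lemma}
\label{l:small}
For all $x\in\Omega$,
\begin{gather}
\label{m4}
\E\big[\Phi(x)^4e^{2q|\Phi(x)|}\big]\le CL^{-5/4},\\
\label{m12}
|\E\Phi(x)|+\E\Phi(x)^2\le CL^{-1},\\
\label{m2}
\E\Phi(x)^2=\int Y_{m_0}(x,y)m_0(y)G(x,y)\,dy+O(L^{-9/8}).
\end{gather}
Moreover, $\rho_j=c_j(1+O(L^{-1}))$.
\end{lemma}

\begin{proof}
{\it Step 1. An identity for the moments.} We have $1-v(y)\le\sum_i\chi_{B(y,2a)}(y_i)$. Hence \eqref{insert}, H\"older's inequality, and Lemma~\ref{l:exp} give
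\begin{equation}
\label{occupied}
\E\big[(1-v(y))e^{q|\Phi(y)|+q|\Phi(x)|}\big]\le CL^{-2}.
\end{equation}
Define $\calN(y,t)=\sum_jq_jc_j(y)(1-e^{-q_jt})$. Then $\calN(y,0)=0$. Since charges of both signs are present,
\begin{equation}
\label{Nprime}
cL^{-2}\theta(y)\le\partial_t\calN(y,t)\le C_1L^{-2}\theta(y)e^{q|t|}\qquad\forall t\in\R.
\end{equation}
Fix $x\in\Omega$ and $p\in\{1,2,4\}$, and let $Z=\Phi(x)^{p-1}$. By \eqref{insert} and \eqref{pi},
\[
\E[\Phi(\cdot)Z]=\int g(\cdot,y)f(y)\,dy,\qquad f(y)=-\E[\calN(y,\Phi(y))Z]+f_1(y)+f_2(y),
\]
where
\begin{align*}
f_1(y)&=\sum_jq_jc_j(y)\,\E\big[(\tau_j(y)v(y)-1)e^{-q_j\Phi(y)}Z\big],\\
f_2(y)&=\sum_jq_j\,\E\big[\pi_j(y)\big((\Phi(x)+q_jg(x,y))^{p-1}-Z\big)\big].
\end{align*}
Lemma~\ref{l:exp} gives $|f|\le CL^{-2}$, so $\E[\Phi(\cdot)Z]=Gf+O(L^{-2})$ by \eqref{gG}. For any bounded $m\ge0$ vanishing outside $\Lambda$, we have $Gf=Y_m(f+mGf)$. Therefore, by \eqref{green},
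\begin{equation}
\label{master}
\E\Phi(x)^p=\int Y_m(x,y)\left(f_0+f_1+f_2\right)(y)\,dy+O(L^{-2}),
\end{equation}
where
\[
f_0(y)=\E\big[\big(m(y)\Phi(y)-\calN(y,\Phi(y))\big)Z\big].
\]
Writing $\|\cdot\|_r$ for the $L^r$ norm of a random variable, we also have by \eqref{occupied}
\begin{equation}
\label{f1}
|f_1|\le CL^{-2}\theta\left(L^{-1}\|Z\|_{4/3}+L^{-2}\right).
\end{equation}

{\it Step 2. The fourth moment.} Let $p=4$ and $\mu=\sup_x\|\Phi(x)\|_4$. Take $m=AL^{-2}\theta$ with $A=L^{1/3}$, and define $T$ by $C_1e^{qT}=A$. By \eqref{Nprime}, the quotient $\calN(y,t)/t$ is at least $cm/A$, and it can exceed $m$ only if $|t|>T$. Hence
\[
|mt-\calN(y,t)|\le(1-c/A)\,m|t|+CL^{-2}\theta\,e^{q|t|}\chi_{\{|t|>T\}}.
\]
We have $e^{q|t|}\chi_{\{|t|>T\}}\le CA^{-5}e^{6q|t|}$. H\"older's inequality and Lemma~\ref{l:exp} thus give
\[
|f_0|\le(1-c/A)\,m\mu^4+CL^{-2}\theta A^{-5},\qquad|f_2|\le CL^{-2}\theta\left(\mu^2g+g^3\right),
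\]
where $g=g(x,\cdot)$. By \eqref{green}, \eqref{g}, and Lemma~\ref{l:green}(1),
\[
\int Y_mL^{-2}\theta\le\frac1A,\qquad\int Y_mL^{-2}\theta g\le\frac C{\sqrt A\,L},\qquad\int Y_mL^{-2}\theta g^3\le\frac C{L^2}.
\]
We insert these bounds and \eqref{f1} into \eqref{master} and take the supremum over $x$. After subtracting $(1-c/A)\mu^4$ and multiplying by $A/c$, we find
\[
\mu^4\le C\Big(A^{-5}+\frac{\mu^3}L+\frac{\sqrt A\,\mu^2}L+\frac A{L^2}\Big).
\]
By Young's inequality, $\mu^4\le CL^{-5/3}$. In particular, the event $|\Phi(x)|>1$ has probability at most $CL^{-5/3}$. On this event we have $\Phi^4e^{2q|\Phi|}\le Ce^{3q|\Phi|}$, and $\|e^{3q|\Phi|}\|_4\le C$. H\"older's inequality now proves \eqref{m4}.

{\it Step 3. The first two moments.} Take $m=m_0=\partial_t\calN(\cdot,0)$, which is comparable to $L^{-2}\theta$. Then
\[
|mt-\calN(y,t)|\le Cm\,t^2e^{q|t|}.
\]
For $p=2$, \eqref{m4} gives $|f_0|\le CmL^{-5/8}\|Z\|_2$. Also, $f_2=\sum_jq_j^2\rho_j\,g\le Cmg$. Hence \eqref{master}, \eqref{f1}, and Lemma~\ref{l:green}(1) yield
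\[
\|\Phi(x)\|_2^2\le CL^{-5/8}\|\Phi(x)\|_2+CL^{-1},
\]
so that $\E\Phi(x)^2\le C/L$. For $p=1$, we have $f_2=0$, $|f_1|\le Cm/L$, and
\[
|f_0|\le Cm\,\E\big[\Phi^2+\Phi^4e^{2q|\Phi|}\big]\le Cm/L.
\]
This proves \eqref{m12}.

By \eqref{m4} and \eqref{m12}, $\E[|\Phi|^3e^{q|\Phi|}]\le CL^{-9/8}$. Taylor's formula, \eqref{pi}, and \eqref{occupied} then give
\begin{equation}
\label{rhoexp}
\rho_j=c_j\tau_j\Big(1-q_j\E\Phi+\frac{q_j^2}2\E\Phi^2+O(L^{-9/8})\Big).
\end{equation}
In particular, $\rho_j=c_j(1+O(L^{-1}))$. Returning to $p=2$, we now know that $|f_0|+|f_1|\le CmL^{-9/8}$ and $f_2=mg\,(1+O(L^{-1}))$. By \eqref{g}, replacing $g$ by $G$ in \eqref{master} costs $O(L^{-2})$. This proves \eqref{m2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:PB}]
By \eqref{gG}, $\Psi-\psi=\E\Phi+O(L^{-2})$. Part (1) thus follows from Lemma~\ref{l:small}. For $x\in\Lambda$, the resolvent identity shows that the integral in \eqref{m2} equals $2(W-W[m_0])(x)$. Substituting these two relations and the formula \eqref{pi} for $\tau_j$ into \eqref{rhoexp}, we obtain Part (2).
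\end{proof}

\subsection{Changes of the Medium Far from the Ions}

We call a system \emph{undisturbed} if $\phi=0$ and $|W|\le C/L$ on $\Lambda$. For such a system we take $W_*=0$. Then $\psi=0$ and $\sum_jq_jc_j=0$, so that $\varrho$ is the smeared charge of the ions and $\Phi$ is its potential.

By Jensen's inequality, two systems with the same weight and with energies $U_0,U_1$ satisfy
\begin{equation}
\label{jensen}
\E_0(U_0-U_1)\le\log\Xi_1-\log\Xi_0\le\E_1(U_0-U_1).
\end{equation}
Let $\zeta$ be a Lipschitz function that is constant outside a ball and vanishes within distance $a$ of $\Lambda$. Caccioppoli's inequality and \eqref{m12} give
\begin{equation}
\label{cacc}
\E\int\zeta^2|\nabla\Phi|^2dx\le C\int|\nabla\zeta|^2\,\E\Phi^2dx\le\frac CL\int|\nabla\zeta|^2dx.
\end{equation}

\begin{lemma}
\label{l:swap}
Consider two undisturbed systems with $\Omega=\R^3$, $\nu=0$, and the same weight. Let $\zeta$ be as above, and suppose that the two coefficients differ only where $\zeta=1$. Then
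\[
|\log\Xi_1-\log\Xi_0|\le\frac CL\int|\nabla\zeta|^2dx.
\]
\end{lemma}

\begin{proof}
By \eqref{Usmeared} and Lemma~\ref{l:green}(3), $|U_1-U_0|\le C\int\zeta^2|\nabla G_i\varrho|^2$ for both $i=0$ and $i=1$. Apply \eqref{jensen} and \eqref{cacc}.
\end{proof}

\section{Proofs of Theorem~\ref{t:solv} and Corollary~\ref{c:force}}
\label{s:proofsolv}

\begin{proof}[Proof of Theorem~\ref{t:solv}]
In Step 1, we build the solute inside a ball from which the ions have been removed, and so reduce the free energy to the minimum \eqref{I}. In Step 2, we estimate the image energy near $\Gamma$. In Step 3, we compare \eqref{I} with \eqref{E}. In Step 4, we treat $D=\R^3$; until then $D$ is bounded.

\medskip
{\it Step 1.} For $s,t\in[0,1]$, multiply the weight of the system with the solute by $s$ inside $LB_*$, and multiply $\phi$ by $t$. Let $\Xi(s,t)$ be the resulting partition function. Let $I(s,t)$ be the minimum \eqref{I} with $W_*=W\chi_{LB_*}$. By Lemma~\ref{l:green}(2), $|W|\le C/L$ outside $LB_*$. By \eqref{green}, $|\phi|\le C$ on $\Lambda$. Hence \eqref{hyp} holds uniformly in $s$, $t$, and $D$.

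The minimizers in \eqref{I} are uniformly bounded and depend continuously on $(s,t)$. Thus $I$ may be differentiated with the minimizer held fixed. By Theorem~\ref{t:PB}(1),
\begin{align*}
\partial_t(\log\Xi-I)&=-\int\phi\sum_jq_j(\rho_j-c_j)\,dx=-\sum_iLQ_i(\Psi-\psi)(Lx_i)=O(1),\\
\partial_s(\log\Xi-I)&=\frac1s\int_{LB_*}\sum_j(\rho_j-c_j)\,dx=O(1)\qquad(s>0).
\end{align*}
At $(s,t)=(0,0)$ the minimizer is zero, so $I(0,0)=L\Pi|D\setminus B_*|$. Therefore
\[
\log\Xi_\Gamma=\log\Xi(0,0)+I(1,1)-L\Pi|D\setminus B_*|+O(1).
\]
Let $\Xi_\emptyset(0)$ be the partition function without the solute and with the ions removed from $LB_*$. The same computation in $s$ gives
\[
\log\Xi_\emptyset=\log\Xi_\emptyset(0)+L\Pi|B_*|+O(1).
\]
The two emptied systems are undisturbed. We apply Lemma~\ref{l:swap} with $\zeta=1$ on $\frac12LB_*$ and $\zeta=0$ outside $\frac34LB_*$, chosen so that $\int|\nabla\zeta|^2\le CL$. It gives $\log\Xi(0,0)=\log\Xi_\emptyset(0)+O(1)$. Hence
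\begin{equation}
\label{F1}
F_{L,D}[\Gamma]=Le_\Gamma-I(1,1)+L\Pi|D|+O(1).
\end{equation}

\medskip
{\it Step 2.} Let $x\in LB_*$ have distance $d\ge a$ from $L\Omega_-$. We claim that
\begin{equation}
\label{image}
|W(x)-\alpha/d|\le CL^{-1}\left(1+|\log(d/L)|\right).
\end{equation}
Choose coordinates $y=(y',y_3)$ centered at a nearest point of $L\Gamma$, with $x=(0,d)$. We compare our medium with the one in which the solute is the half-space $\{y_3<0\}$. In that medium the self-energy at $x$ is $\alpha/d$. By the method of images, its Green's function with pole $x$ has gradient bounded by $C|y-x|^{-2}$.

The set $S$ where the two coefficients differ is contained in
\[
\{|y_3|\le C|y'|^2/L\}\cup\{|y|\ge cL\}.
\]
It does not meet $B(x,d)$, so $|y-x|\ge(d+|y|)/3$ on $S$. Lemma~\ref{l:green}(3) with $f=s_x$ bounds the left-hand side of \eqref{image} by
\[
C\int_S\frac{dy}{(d+|y|)^4}\le\frac CL\int_0^{cL}\frac{r^3\,dr}{(d+r)^4}+\frac CL.
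\]
This proves the claim.

\medskip
{\it Step 3.} We rescale lengths by $L$ and write $\delta(x)={\rm dist}(x,\Gamma)$. On $\Omega_+\cap B_*$, define
\[
h_j(x)=\chi_{\{L\delta\ge a\}}(x)\,e^{-q_j^2W(Lx)}-1,
\]
and set $h_j=0$ elsewhere. By Lemma~\ref{l:green}(2), $|h_j|\le C/(1+L\delta)$. Hence $\|h_j\|_{L^{6/5}}\le CL^{-5/6}$. Let $J[u]$ be the functional in braces in \eqref{E}, and let
\[
P[u]=\sum_jc_j^\infty\int h_j\,e^{-q_j(\phi_\Gamma+u)}dx.
\]
Then \eqref{F1} reads
\begin{equation}
\label{F2}
F_{L,D}[\Gamma]=L\left(e_\Gamma+\Pi|\Omega_-|-\min(J+P)\right)+O(1).
\end{equation}
Let $u_0$ and $u_1$ minimize $J$ and $J+P$, respectively. Both are bounded by \eqref{ubound}. The convexity of $B$ and the Sobolev inequality give
\begin{align*}
J[u_1]-J[u_0]&\ge c\|\nabla(u_1-u_0)\|_{L^2}^2,\\
|P[u_1]-P[u_0]|&\le CL^{-5/6}\|\nabla(u_1-u_0)\|_{L^2}.
\end{align*}
It follows that $\min(J+P)=\min J+P[u_0]+O(L^{-5/3})$.

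By \eqref{image}, at the points of $\Omega_+\cap B_*$ with $\delta\ge a/L$,
\[
h_j=-\frac{q_j^2\alpha}{L\delta}+O\Big(\frac{1+|\log\delta|}L+\frac1{(L\delta)^2}\Big).
\]
The integral of the error term is $O(1/L)$, and so is the contribution of $\{\delta<a/L\}$. The function $\psi_\Gamma=\phi_\Gamma+u_0$ is H\"older continuous near $\Gamma$, uniformly in $D$ \cite[Theorem 8.24]{GT}. Integrating in normal coordinates, we obtain
\[
P[u_0]=-\frac{\alpha\log L}L\int_\Gamma\sum_jq_j^2c_j^\infty e^{-q_j\psi_\Gamma}\,dS+O(L^{-1}).
\]
The integrand is $B''(\psi_\Gamma)$. Together with \eqref{F2}, this proves the theorem for bounded $D$.

\medskip
{\it Step 4.} Let bounded containers increase to $\R^3$. Since $B\ge0$, the functionals $J$ increase to the functional for $D=\R^3$. The latter is finite at any $u\in H\cap L^\infty$ that equals $-\phi_\Gamma$ outside $B_*$. Thus the minimizers are bounded in $H$. By weak lower semicontinuity, the minima converge to the minimum for $D=\R^3$, and the minimizers converge weakly to its minimizer. The H\"older estimate makes this convergence uniform on $\Gamma$. The inequality therefore passes to the limit.
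\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:force}]
The constants in Theorem~\ref{t:solv} are uniform over $\Gamma_t$ for small $t$. Up to an error $O(\log L/(L|t_L|))$, the quotient in the corollary is therefore the difference quotient of $E_D[\Gamma_t]+\Pi|T_t(\Omega_-)|$ at $t=0$. The derivative of the volume is $\int_\Gamma V\cdot n\,dS$.

The derivative of $E_D[\Gamma_t]$ is given in \cite[Theorem 3.2]{LZZ} for a bounded grounded domain. In our setting it is obtained as follows. Spread each $Q_i$ uniformly over a small ball in $\Omega_-$, centered at $x_i$ and disjoint from the support of $V$. Call the resulting density $f$. By the mean-value property and a change of variables,
\[
E_D[\Gamma_t]={\rm const}-\min_{\psi\in H}\Big\{\int\frac{\ve_\Gamma}2A_t\nabla\psi\cdot\nabla\psi+\int_{\Omega_+\cap D}B(\psi)J_t-\int f\psi\Big\},
\]
where $J_t=\det\nabla T_t$ and $A_t=J_t(\nabla T_t)^{-1}(\nabla T_t)^{-T}$. The minimizers are uniformly bounded and continuous in $t$. Hence the derivative at $t=0$ is
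\[
-\int\frac{\ve_\Gamma}2\left[(\nabla\cdot V)|\nabla\psi_\Gamma|^2-2(\nabla V)\nabla\psi_\Gamma\cdot\nabla\psi_\Gamma\right]dx-\int_{\Omega_+}B(\psi_\Gamma)\,\nabla\cdot V\,dx.
\]
The integration by parts in \cite[Section 5, Steps 3 and 4]{LZZ} takes place on the support of $V$, and it converts this expression into $\int_\Gamma q_\Gamma\,V\cdot n\,dS$.
\end{proof}

\section{Proof of Theorem~\ref{t:OS}}
\label{s:proofOS}

\begin{proof}[Proof of Theorem~\ref{t:OS}]
An error of any fixed size per unit volume would overwhelm the surface tension as $R\to\infty$. We therefore change the system only in layers along surfaces, so that the bulk contributions cancel exactly. Fix $h\ge1$ and set $\ell=hL$. We shall let $R$, then $L$, and finally $h$ tend to infinity. Constants depend on $h$ or $L$ only where a subscript says so.

In Step 1, we show that cubes separated by empty layers of thickness of order $\ell$ are almost independent. In Steps 2 and 3, we compute the free energy of filling the layer along the wall. In Step 4, we do the same for layers in the bulk. In Step 5, we evaluate the difference.

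\medskip
{\it Step 1.} Divide $Q_{nR}$ into $n^3$ cubes of side $R$, and let $d(x)$ be the distance from $x$ to the union of their boundaries. Let $\Xi'_n$ be the partition function in the homogeneous medium $\ve_+$, with the ions confined to $Q_{nR}\cap\{d\ge\ell\}$. For $n=1$ and the same weight, let $\Xi''$ be the partition function when $\ve=\ve_-$ outside $Q_R$. Let $\Xi^0$ be the one when $\ve=\ve_+$ and $\Omega=Q_R\cap\{d>\ell/4\}$. We claim that
\begin{equation}
\label{decouple}
|\log\Xi'_n-n^3\log\Xi^0|\le\frac{Cn^3R^2}{hL^2},\qquad|\log\Xi''-\log\Xi^0|\le\frac{CR^2}{hL^2}.
\end{equation}
By Lemma~\ref{l:green}(2), all the systems used in this step are undisturbed.

Let $S=\{d\le\ell/4\}$. Starting from $\Xi'_n$, we take $\nu=t\chi_S$ and increase $t$ from $0$ to $\ell^{-2}$. By \eqref{Usmeared} and \eqref{m12},
\[
0\le\partial_t\log\Xi=\frac12\int_S\E\Phi^2dx\le\frac{Cn^3R^2\ell}L.
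\]
The total change is thus at most $Cn^3R^2/(hL^2)$.

Let $G_1$ be the Green's function at $t=\ell^{-2}$, and let $\langle\cdot,\cdot\rangle$ be the bilinear form of the corresponding operator $\calA$. Let $G_0$ be the Dirichlet Green's function of $\R^3\setminus S$. Different cubes do not interact through $G_0$, so the partition function for $G_0$ is $(\Xi^0)^{n^3}$. Put $\Phi=G_0\varrho$, extended by zero, and $u=G_1\varrho-\Phi$. Then $\langle u,\Phi\rangle=0$, and hence $2(U_1-U_0)=\langle u,u\rangle\ge0$.

Choose $\zeta$ equal to $1$ on $\{d\le\ell/3\}$ and to $0$ on $\{d\ge\ell/2\}$, with $|\nabla\zeta|\le C/\ell$. The function $(1-\zeta)u$ is a test function for both equations, so $\langle u,(1-\zeta)u\rangle=0$. Also $\zeta\varrho=0$. Therefore
\[
\langle u,u\rangle=\langle u,\zeta u\rangle=-\int\ve_+\nabla\Phi\cdot\nabla(\zeta u)\,dx.
\]
Poincar\'e's inequality on balls of radius $\ell$ centered on the faces gives $\ell^{-2}\int_{\{d\le\ell/2\}}u^2\le C\langle u,u\rangle$. It follows that
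\[
\langle u,u\rangle\le C\int_{\{d\le\ell/2\}}|\nabla\Phi|^2dx.
\]
By \eqref{cacc}, $\E_0(U_1-U_0)\le Cn^3R^2/(hL^2)$. The first estimate in \eqref{decouple} now follows from \eqref{jensen}.

For the second estimate, we apply Lemma~\ref{l:swap} with a cutoff function that equals $1$ outside $Q_R$ and $0$ on $Q_R\cap\{d\ge\ell/2\}$. It gives $|\log\Xi''-\log\Xi'_1|\le CR^2/(hL^2)$.

\medskip
{\it Step 2.} We connect $\Xi''$ to $\Xi_R$ through the weights
\[
\theta=s\chi_{\{a\le d<\ell\}}+\chi_{\{d\ge\ell\}}\quad\mbox{in }Q_R,\qquad0\le s\le1,
\]
and we take $W_*=W\chi_{\{d<\ell\}}$. Since $|W|\le C/d$, \eqref{hyp} holds with $K$ independent of $s$, $h$, and $R$. We claim that
\begin{equation}
\label{psismall}
|\psi|+|\Psi|\le C_hL^{-1}\log L.
\end{equation}
By Theorem~\ref{t:PB}, it suffices to bound $\psi$. By charge neutrality and \eqref{Nprime}, the equation \eqref{PBgeneral} can be written as $(\calA+m)\psi=f$, where
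\[
cL^{-2}\theta\le m\le CL^{-2}\theta,\qquad f=\sum_jq_jz_j\theta\big(e^{-q_j^2W_*}-1\big).
\]
The function $f$ is supported in the layer $Q_R\cap\{d<\ell\}$, and $|f|\le CL^{-2}/(a+d)$.

Fix $x$, and cover this layer by balls $B'$ of radius $5\ell$, centered on $\partial Q_R$ and with bounded overlap. Each of them satisfies $\int_{B'}|f|\le C_hL^{-1}\log L\int_{B'}m$. If ${\rm dist}(x,B')\ge20\ell$, Harnack's inequality gives
\[
\int_{B'}Y_m(x,y)|f(y)|\,dy\le\frac{C_h\log L}L\int_{B'}Y_m(x,y)m(y)\,dy.
\]
We sum these inequalities using \eqref{green}. There are boundedly many remaining balls, and each contributes at most $C\int_{B'}|f(y)||x-y|^{-1}dy\le C_hL^{-1}\log L$. This proves \eqref{psismall}.

\medskip
{\it Step 3.} Let $x$ be a point of the layer at distance more than $2L^{3/2}$ from the edges of $Q_R$. In $B(x,L^{3/2})$, we compare our medium with the one that has a single planar wall. In the latter we use the function $\tilde m$ that vanishes on the solute side and equals
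\[
\ve_+\kappa^2L^{-2}\left(s\chi_{\{d<\ell\}}+\chi_{\{d\ge\ell\}}\right)
\]
on the solvent side. By \eqref{psismall}, in this ball
\[
|m_0-\tilde m|\le C_hL^{-2}\Big(\frac{\chi_{\{d<\ell\}}}{a+d}+\frac{\log L}L\Big).
\]
Lemma~\ref{l:green}(2) shows that $W[m_0](x)$ differs from the planar self-energy $\widetilde W[\tilde m](x)$ by $O_h(L^{-3/2}\log L)$.

We compute the planar self-energy by rescaling and taking the Fourier transform along the wall. For $\xi>0$ and $k\in[-1,1]$, let $y_{k,s}(\xi;\cdot,\cdot)$ be the Green's function on $(0,\infty)$ of
\begin{equation}
\label{ode}
-u''+\left(\xi^2+s\kappa^2\chi_{(0,h)}+\kappa^2\chi_{[h,\infty)}\right)u,\qquad(1+k)u'(0)=(1-k)\xi u(0).
\end{equation}
The boundary condition comes from matching with $e^{\xi t}$ on the solute side $t<0$. Then
\begin{gather*}
\widetilde W[\tilde m](x)=\frac\alpha d-\frac{w_{k,s}(d/L)}{2\ve_+L},\\
w_{k,s}(t)=\frac1{2\pi}\int_0^\infty\Big[\frac{1+ke^{-2\xi t}}{2\xi}-y_{k,s}(\xi;t,t)\Big]\xi\,d\xi.
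\end{gather*}
The integrand is nonnegative, and $w_{k,s}\le C$ by Lemma~\ref{l:green}(1).

We insert this into \eqref{boltz} and expand the exponential using \eqref{psismall}. Since $\sum_jq_jz_j=0$, the mean potential drops out at first order:
\[
\frac1s\sum_j\rho_j(x)=\sum_jz_je^{-q_j^2\alpha/d}+\frac{\kappa^2w_{k,s}(d/L)}{2L^3}+O_h\Big(\frac{\log L}{L^3d}+L^{-25/8}\Big).
\]
The integral of the left-hand side over the layer is $\partial_s\log\Xi$. The neighborhood of the edges contributes $O_{h,L}(R)$. Define
\[
S_k=\frac{\kappa^2}2\int_0^1\int_0^hw_{k,s}(t)\,dt\,ds.
\]
Integrating in $s$ and using \eqref{decouple}, we obtain
\begin{equation}
\label{wall}
\frac{L^2}{6R^2}\log\frac{\Xi_R}{\Xi^0}=\sum_jc_j^\infty\int_a^\ell e^{-q_j^2\alpha/x}dx+S_k+\mathcal R.
\end{equation}
Here and below, $\mathcal R$ stands for a quantity of size $O(h^{-1})+O_h(L^{-1/8})+O_{h,L}(R^{-1})$.

\medskip
{\it Step 4.} We connect $\Xi'_n$ to $\Xi^{\rm hom}_{nR}$ in the same way, giving the weight $s$ to $Q_{nR}\cap\{d<\ell\}$. Now $W=0$ and $\psi=0$. The layers along $\partial Q_{nR}$ and the neighborhoods of the edges contribute $O_{h,L}(n^2R^2+n^3R)$.

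Near an interior face, the planar comparison problem is symmetric under reflection in that face. On each side, its Green's function is the average of those with the Neumann and the Dirichlet condition on the face. These are the cases $k=1$ and $k=-1$ of \eqref{ode}. The argument of Step 3 and \eqref{decouple} thus give
\begin{equation}
\label{bulk}
\frac{L^2}{6R^2}\Big(\frac{\log\Xi_{nR}^{\rm hom}}{n^3}-\log\Xi^0\Big)=\Pi\ell+\frac{S_1+S_{-1}}2+\mathcal R+O_{h,L}(n^{-1}).
\end{equation}
Since $\Xi_r^{\rm hom}$ increases with $r$, the upper and lower limits of $r^{-3}\log\Xi_r^{\rm hom}$ can be computed along $r=nR$. By \eqref{bulk}, they differ by $O_{h,L}(1/R)$ for every large $R$. Hence $p(L)$ exists. Letting $n\to\infty$ in \eqref{bulk} and subtracting \eqref{wall}, we get
\begin{equation}
\label{gammaS}
L^2\gamma_R(L)=\Pi a+\sum_jc_j^\infty\int_a^\ell\big(1-e^{-q_j^2\alpha/x}\big)dx+\frac{S_1+S_{-1}}2-S_k+\mathcal R.
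\end{equation}

\medskip
{\it Step 5.} Let $\omega=(\xi^2+\kappa^2)^{1/2}$ and $r=(\omega-\xi)/(\omega+\xi)$. Let $u_s$ be the function that is annihilated by the differential operator in \eqref{ode} and equals $e^{-\omega(t-h)}$ for $t\ge h$. Set
\[
\Delta_s=(1-k)\xi u_s(0)-(1+k)u_s'(0).
\]
Let $\tilde u_s$ be the solution with $\tilde u_s(0)=1+k$ and $\tilde u_s'(0)=(1-k)\xi$. Then $\Delta_s$ is the Wronskian of these two solutions, so $y_{k,s}(\xi;t,t)=\tilde u_s(t)u_s(t)/\Delta_s$. Differentiating the equation for $u_s$ with respect to $s$ and testing with $\tilde u_s$, we find
\[
\partial_s\log\Delta_s=\kappa^2\int_0^hy_{k,s}(\xi;t,t)\,dt.
\]
Solving the equation for $s=1$ and $s=0$ gives
\[
\Delta_1=(\omega+\xi)e^{\omega h}(1+kr),\qquad\Delta_0=(\omega+\xi)e^{\xi h}(1+kre^{-2\xi h}).
\]
Consequently,
\[
S_k=\frac1{4\pi}\int_0^\infty\Big[\frac{\kappa^2h}{2\xi}-(\omega-\xi)h+\frac{k\kappa^2(1-e^{-2\xi h})}{4\xi^2}-\log\frac{1+kr}{1+kre^{-2\xi h}}\Big]\xi\,d\xi.
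\]
The first two terms do not depend on $k$, and they cancel in \eqref{gammaS}. Since $|\log(1+kre^{-2\xi h})|\le-\log(1-e^{-2\xi h})$, the denominator in the logarithm contributes $O(h^{-2})$.

We integrate the remaining terms over $0<\xi<T$ and let $T\to\infty$. First,
\[
\int_0^T\frac{1-e^{-2\xi h}}\xi\,d\xi=\log(2hT)+\gamma_{\rm E}+o(1).
\]
Next, $\xi^2=\kappa^2(1-r)^2/(4r)$, and $r(T)\sim\kappa^2/(4T^2)$. Hence
\begin{align*}
\int_0^T\log(1+kr)\,\xi\,d\xi&=\frac{\kappa^2}8\int_{r(T)}^1\left(r^{-2}-1\right)\log(1+kr)\,dr\\
&=\frac{\kappa^2}8\Big[2k\log\frac{2T}\kappa+1+k-\frac{(1+k)^2}k\log(1+k)\Big]+o(1),
\end{align*}
where the last term in the brackets is zero for $k=-1$. The average of this expression over $k=\pm1$ is $\kappa^2(1-2\log2)/8+o(1)$. Therefore
\begin{align*}
\frac{S_1+S_{-1}}2-S_k&=\frac{\kappa^2}{32\pi}\Big[-2k\log(\kappa h)-2k\gamma_{\rm E}+k+2\log2\\
&\qquad\qquad-\frac{(1+k)^2}k\log(1+k)\Big]+O(h^{-2}).
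\end{align*}
Finally, $\sum_jc_j^\infty q_j^2\alpha=k\kappa^2/(16\pi)$ by \eqref{constants}. The sum in \eqref{gammaS} thus equals
\[
\frac{k\kappa^2}{16\pi}\log\frac{hL}a+\sum_jc_j^\infty\int_a^\infty\Big(1-e^{-q_j^2\alpha/x}-\frac{q_j^2\alpha}x\Big)dx+O(L^{-1}).
\]
The terms in $\log h$ cancel, and \eqref{gammaS} becomes $L^2\gamma_R(L)=\sigma(L)+\mathcal R$. We conclude that
\[
\limsup_{L\to\infty}\ \limsup_{R\to\infty}\ \left|L^2\gamma_R(L)-\sigma(L)\right|\le\frac Ch.
\]
Since $h\ge1$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
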